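\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[centering,margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\la{\lambda}
\def\R{\mathbb R}
\def\ag{\mathfrak a}
\def\Hc{\mathcal H}
\def\Kc{\mathcal K}
\def\Mc{\mathcal M}
\def\Gs{\mathsf G}
\def\xs{\mathsf x}
\def\es{\mathsf e}
\def\Ad{\operatorname{Ad}}
\newcommand{\ha}[1]{\left\langle#1\right\rangle}

\begin{document}

\title{Quantum higher Teichm\"uller theory of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cluster quantization of Fock, Goncharov and Shen assigns a unitary representation of the mapping class group to a split simple group $G$ and a surface with at least one puncture. We remove the need for a puncture. For every $G$, every $b>0$ and every closed surface of genus at least two, we construct a Hilbert space, a projective unitary representation of the mapping class group on it, and operators quantizing the eigenvalues of the monodromy along each simple closed curve. Diagonalizing these operators along any multicurve decomposes the representation into the cluster representations of the cut surface. This provides a quantization of the Hitchin component, together with a solution of the Moore--Seiberg relations in all ranks. The role played in type $A$ by the $b$\,-Whittaker transform is taken over by an infinite product of quantum dilogarithms.
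\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a split simple adjoint group and $S$ a closed oriented surface of genus $g\ge2$. In 1992 Hitchin \cite{Hit92} found a component in the space of $G(\R)$-local systems on $S$ which is a ball of dimension $(2g-2)\dim G$, and which for $G=PGL_2$ is the Teichm\"uller space. It is symplectic and carries an action of the mapping class group $\Gamma_S$. Its quantization is expected to be the space of conformal blocks of the Toda field theory, see \cite{Ver90} for rank one. For surfaces with punctures, the quantization was carried out by Chekhov--Fock and Kashaev for $PGL_2$ \cite{CF99,Kas98}, by Fock and Goncharov for $PGL_n$ \cite{FG06a,FG09}, and by Goncharov and Shen for all $G$ \cite{GS19}. All these constructions start from an ideal triangulation, and so none of them applies to $S$ itself.

One can cut $S$ along a curve and quantize the resulting punctured surface. The difficulty is to compare different cuts. For punctured surfaces, the effect of a cut is predicted by the modular functor conjecture of \cite{FG09}. In rank one, Teschner \cite{Tes05} used Kashaev's diagonalization of the Dehn twist \cite{Kas01} to obtain a representation of the Moore--Seiberg groupoid, and a Virasoro modular functor has recently been built from Liouville theory in \cite{BGKRX26}. For $PGL_n$, Schrader and Shapiro reduced the cutting problem to the $q$-Toda chain \cite{SS17}, proved the unitarity of the $b$\,-Whittaker transform \cite{SS18}, and established the algebraic form of the conjecture \cite{SS25}. As far as we know, a representation of $\Gamma_S$ compatible with the cluster quantization has not been constructed for a closed surface in any rank greater than one. Constructing it is the goal of the present paper.

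Let $\ag$ be the real span of the roots of $G$, let $C\subset\ag$ be the open dominant chamber, and put $\xi^*=-w_0\xi$. A \emph{multicurve} $\sigma$ is a non-empty set of disjoint, pairwise non-isotopic, essential simple closed curves. Cutting $S$ along $\sigma$ and shrinking the boundary circles gives a surface $S_\sigma$ with two punctures $c_\pm$ for each $c\in\sigma$. For $\mu\in\ag^\sigma$, let $\Hc_{G,S_\sigma}(\mu,\mu^*)$ be the cluster Hilbert space of $S_\sigma$ with parameters $\mu_c$ at $c_+$ and $\mu_c^*$ at $c_-$. The sign $\doteq$ denotes equality up to a constant phase.

\begin{theorem}
\label{main}
For every $G$, every $b>0$ and every closed surface $S$ of genus $g\ge2$, there exist a Hilbert space $\Hc_{G,S}$, a projective unitary representation $\varrho$ of $\Gamma_S$ on it, and an $\ag$-valued self-adjoint operator $\la_c$ for each oriented essential simple closed curve $c$, with the following properties.
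\begin{enumerate}
\item We have $\varrho(\phi)\la_c\varrho(\phi)^{-1}=\la_{\phi(c)}$. Reversing $c$ replaces $\la_c$ by $\la_c^*$, and the operators of disjoint curves strongly commute. The Dehn twist acts by $\varrho(\tau_c)\doteq e^{\pi i|\la_c|^2/2}$.
\item For every multicurve $\sigma$ there is a unitary equivalence
$$
\iota_\sigma\colon\int^\oplus_{C^\sigma}\Hc_{G,S_\sigma}(\mu,\mu^*)\,d\mu\longrightarrow\Hc_{G,S}
$$
which identifies $\la_c$ with multiplication by $\mu_c$ for all $c\in\sigma$. A mapping class preserving every oriented curve of $\sigma$ acts on the fibers by the intertwiners of \cite{FG09,GS19}.
\item We have $\iota_{\sigma\cup c}\doteq\iota_\sigma\Gs_c$ and $\varrho(\phi)\iota_\sigma\doteq\iota_{\phi(\sigma)}\phi_\sigma$. Here $\Gs_c$ is the gluing operator of Section~\ref{sec-glue}, and $\phi_\sigma$ is the transport of structure of Section~\ref{sec-charts}. These two conditions determine $\Hc_{G,S}$ and $\varrho$ up to unitary equivalence.
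\end{enumerate}
\end{theorem}

Theorem~\ref{main} does not follow from a cutting theorem for punctured surfaces alone, for three reasons. First, the cluster Hilbert spaces are defined only up to phases depending on $\mu$, and on a closed surface there is no ambient triangulation to fix them. In Section~\ref{sec-charts} we fix them by adjoining twist variables. These are modeled on the gluing invariants of Bonahon and Dreyer \cite{BD14}, and are close in spirit to the tacked circles of \cite{SS25}. Second, one has to cut along curves which have no punctures on one side. Third, successive cuts have to commute up to a constant.

Our approach to the last two points is to define gluing as a limit. We spin a triangulation around the curve, as in the classical theory \cite{FG06a}, and obtain in Section~\ref{sec-glue} an infinite product of quantum dilogarithms. Its compatibility with flips and with other gluings can be checked before passing to the limit, where it reduces to linear algebra. In Section~\ref{sec-unit} we prove that the product is unitary for every $G$. This takes the place of the main theorem of \cite{SS18}, and uses no eigenfunctions. The pentagon identity supplies a positive commutator, and we then follow the method of Kato and Lavine \cite{Kat66,Lav71}. For curves with no punctures on one side we also borrow from \cite{SS25} the device of an auxiliary cut. Finally, in Section~\ref{sec-closed} the gluing operators are assembled into a flat bundle of projective Hilbert spaces over the complex of curves, which is simply connected by a theorem of Harer \cite{Har86}.

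We do not compute the central extension defined by $\varrho$, and we do not compare $\Hc_{G,S}$ with conformal blocks of $W$-algebras.

\section{Non-compact quantum dilogarithms}

We fix $G$ and $b$ from now on. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $W$ the Weyl group, and $(\cdot,\cdot)$ the invariant scalar product on $\ag$ in which the shortest roots have length one. Faddeev's quantum dilogarithm is
$$
\varphi_b(z)=\exp\left(\frac14\int_{\R+i0}\frac{e^{-2izt}}{\sinh(tb)\sinh(tb^{-1})}\frac{dt}{t}\right).
$$
For real $x$ we set
$$
\Phi_j(x)=\varphi_{b|\alpha_j|}\big(x/|\alpha_j|\big),\qquad f_j=\frac1{2\pi i}\frac{\Phi_j'}{\Phi_j},\qquad h_j=\min(1,f_j).
$$
The function $\Phi_j$ has modulus one, and its derivatives grow at most polynomially.

\begin{lemma}
\label{dilog}
The function $f_j$ is positive, and there are constants $A,\kappa>0$ such that
\begin{gather*}
f_j(x+a)\le e^{A|a|}f_j(x),\qquad |\Phi_j(x)-1|\le Ah_j(x),\\
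A^{-1}\min(1,e^{Ax})\le h_j(x)\le A\min(1,e^{\kappa x}).
\end{gather*}
\end{lemma}

\begin{proof}
It suffices to treat $\varphi_b$ and the corresponding function $f$. By the defining integral, $f''$ is a positive multiple of the Fourier transform of $t^2/(\sinh(tb)\sinh(tb^{-1}))$. Also $\log\varphi_b$ and its derivatives decay exponentially at $-\infty$. Hence $f$ is a positive multiple of the convolution of $\max(x,0)$, $\cosh^{-2}(\pi bx)$ and $\cosh^{-2}(\pi b^{-1}x)$. This gives positivity, the first inequality, and the lower bound for $h_j$. It also shows that $f$ is increasing and log-concave. So $f(x-a)\le e^{-\kappa a}f(x)$ for $x\le0\le a$, with $\kappa=f'(0)/f(0)$. The remaining bounds follow, since $|\varphi_b(x)-1|\le2\pi\int_{-\infty}^xf$.
\end{proof}

\section{Quantum cluster mutations}

\subsection{Weyl systems}
Let $E$ be a real vector space with a skew form $\{\cdot,\cdot\}$. A \emph{Weyl system} of $E$ is a family of self-adjoint operators $\xs(v)$, $v\in E$, such that $\es(v)=e^{2\pi i\xs(v)}$ is strongly continuous in $v$ and $\es(v)\es(w)=e^{\pi i\{v,w\}}\es(v+w)$. Thus
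$$
[\xs(v),\xs(w)]=\frac{\{v,w\}}{2\pi i},\qquad \es(v)\xs(w)\es(v)^{-1}=\xs(w)+\{v,w\}.
$$
If the form is non-degenerate, there is a unique irreducible Weyl system. Its restriction to any subspace $F$ is quasi-equivalent to the regular Weyl system of $F$. The operators $\Phi_j(\xs(v))$ preserve the space of smooth vectors, which is the usual Schwartz space.

\begin{remark}
\label{faithful}
The operators $\es(v)$ and $\Phi_j(\xs(v)+a)$ with $v\in F$, $a\in\R$ are multipliers of the twisted group $C^*$-algebra of $F$, on which the regular representation is faithful. So an identity between products of such operators holds in every Weyl system of $F$ once it holds in the regular one.
\end{remark}

A \emph{seed} is a space $E$ as above with a basis, some of whose members are declared frozen. Each unfrozen basis vector $e$ is assigned the length of a simple root $\alpha_j$. The \emph{mutation} at $e$ is a seed $E'$ together with the isometry $L\colon E'\to E$ which sends the new basis to
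$$
-e\qquad\text{and}\qquad e_a+|\alpha_j|^{-2}\max(\{e_a,e\},0)\,e\quad(e_a\ne e).
$$
It turns a Weyl system $\xs$ of $E$ into the Weyl system $\Ad\Phi_j(\xs(e))\circ\xs\circ L$ of $E'$, see \cite{FG09}. A sequence of mutations therefore acts by
\begin{equation}
\label{transf}
\xs\longmapsto\Ad(U)\circ\xs\circ L,\qquad U=\Phi_{j_1}(\xs(\beta_1))\cdots\Phi_{j_m}(\xs(\beta_m)).
\end{equation}
Here $L$ is the composite isometry, which we call the \emph{linear part}. The \emph{arguments} $\beta_k$ are the mutated vectors, carried to $E$ by the preceding linear parts.

\subsection{Polygons}
Let $Q$ be an oriented polygon with at least three sides. We direct each side $s$ so that $Q$ lies on its left, and write $s^-$ for the preceding side. The cluster Poisson charts on the moduli space $\mathscr P_{G,Q}$ form a family of seeds $E_Q$, which depends on $Q$ alone. We use the following results of Goncharov and Shen \cite{GS19}, which extend those of \cite{FG06a,FG06b,FG09}. The overall sign of the skew form is fixed by \eqref{corner}.

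\begin{enumerate}
\item[(Q1)] The frozen basis vectors are $y_s(\alpha_j)$, one for each side and each simple root. We extend $y_s$ linearly to $\ag$, and write $w_s\in\ag$ for the coefficient of $w\in E_Q$ on the side $s$. Any two seeds of $Q$ are connected by mutations, and the resulting transformation \eqref{transf} does not depend on the choice of the sequence.

\item[(Q2)] Let $Q$ be glued from $Q_1$ and $Q_2$ along sides $s$ and $\bar s$. Then the subspace $\{w_{\bar s}=w_s^*\}$ of $E_{Q_1}\oplus E_{Q_2}$ is a seed of $Q$, with new unfrozen basis vectors $y_s(\alpha_j)+y_{\bar s}(\alpha_j^*)$.

\item[(Q3)] The Cartan element comparing the two pinnings at the initial point of $s$ defines \emph{corner vectors} $k_s(\xi)\in E_Q$, linear in $\xi\in\ag$. The vector $k_s(\xi)$ has coefficient $\xi$ on $s$, coefficient $\xi^*$ on $s^-$, and zero on the other sides. It satisfies
\begin{equation}
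\label{corner}
\{k_s(\xi),w\}=(\xi,\,w_s-w_{s^-}^*).
\end{equation}
Corner vectors are preserved by the linear parts of mutations, and they add up when two corners are merged in (Q2).

\item[(Q4)] A triangle with a chosen \emph{apex}, say the initial point of $s$, has a seed for each reduced word of $w_0$. Apart from the frozen vectors of the base, its basis is arranged in $r$ \emph{levels}. Level $j$ is a chain from $y_s(\alpha_j)$ to $y_{s^-}(\alpha_j^*)$ whose members are separated by the letters $j$ of the word, and its sum is $k_s(\alpha_j)$.

Let two such triangles be glued along the sides issuing from their apexes. Their levels join, and we get the seed of a double reduced word. The flip of the diagonal is realized by moving the letters of one triangle past those of the other. A transposition of letters from different levels does nothing. A transposition within level $j$ is the mutation at the vector $e$ between the two letters. This vector satisfies $\{e_\pm,e\}=|\alpha_j|^2$ for its two neighbors $e_\pm$ in the level, and $\{e_a,e\}\le0$ for all other basis vectors.
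\end{enumerate}

\begin{lemma}
\label{flip}
Let triangles $t,t'$ be glued along sides $s,s'$ issuing from their apexes. After the flip they are glued along $s^-$ and $s'^-$, and they keep their seeds and their bases. Each factor $\Phi_j$ of the flip has an argument
$$
y_s(\alpha_j)+y_{s'}(\alpha_j^*)+n,
$$
where $n$ is a combination of unfrozen vectors of $t$ and $t'$, and every $j$ occurs. The linear part is the restriction of the map of $E_t\oplus E_{t'}$ given by
\begin{equation}
\label{flip-linear}
L(w)=w+k_{s'}(w_s^*-w_{s^-})+k_s(w_{s'}^*-w_{s'^-}).
\end{equation}
\end{lemma}

\begin{proof}
Attach to each letter the sum of the vectors preceding it in its level. The linear part of a mutation in (Q4) replaces $(e_-,e,e_+)$ by $(e_-+e,-e,e_++e)$, and fixes the other basis vectors. Hence every letter keeps its sum throughout the process. The argument belonging to a pair of letters is then the difference of their sums in the initial seed, and this has the stated form. At the end, the base vectors and the unfrozen vectors of $t$ and $t'$ are unchanged. Reading off the three remaining vectors of each level gives \eqref{flip-linear}.
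\end{proof}

\section{Charts and twist variables}
\label{sec-charts}

\subsection{The symplectic space of a chart}
\begin{defn}
A \emph{chart} $X$ of a multicurve $\sigma$ is a decomposition of $S_\sigma$ into polygons by ideal arcs, taken up to isotopy, together with a seed for each polygon. Self-folded triangles are allowed.
\end{defn}

Put $\widehat E_X=\bigoplus_QE_Q$, and write $\bar s$ for the side glued to $s$. The sides issuing from a puncture $p$ are permuted counterclockwise by $\rho s=\overline{s^-}$. Set
$$
E_X^\circ=\{w\in\widehat E_X\mid w_{\bar s}=w_s^*\text{ for all }s\},\qquad \la_p(\xi)=-\sum_{s\text{ from }p}k_s(\xi).
$$
The space $E_X^\circ$ is the one quantized in \cite{FG09,GS19}. Its radical has the basis $\la_p(\alpha_j)$, formed by the logarithms of the monodromy eigenvalues at the punctures \cite{GS19}. The cluster Hilbert space of $S_\sigma$ is the irreducible Weyl system of $E_X^\circ$ in which the $\la_p$ take prescribed values.

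Think of the ends of the arcs as points on the curves of $\sigma$. A \emph{crossing} $\gamma=(s,s')$ of $c\in\sigma$ consists of a side $s$ issuing from $c_+$, a side $s'$ issuing from $c_-$, and a homotopy class of paths in $c$ between their initial points. Sliding $s$ to $\rho s$, or $s'$ to $\rho s'$, defines commuting moves $\rho_+$ and $\rho_-$, which act transitively on the crossings of $c$. The only relation is $\rho_+^{m_+}=\rho_-^{m_-}$, where $m_\pm$ are the valences of $c_\pm$. This common power is the action of a Dehn twist along $c$, which we denote by $\tau_c$.

Let $\widetilde E_X$ be spanned by $\widehat E_X$ and by symbols $u_\gamma(\xi)$, linear in $\xi\in\ag$, modulo the relations
\begin{equation}
\label{u-rel}
u_{\rho_+\gamma}(\xi)=u_\gamma(\xi)+k_s(\xi),\qquad u_{\rho_-\gamma}(\xi)=u_\gamma(\xi)+k_{s'}(\xi^*).
\end{equation}
If the names $c_\pm$ are exchanged, $u_\gamma(\xi)$ is renamed $u_\gamma(\xi^*)$. The relations imply
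$$
\la_{c_+}(\xi)=\la_{c_-}(\xi^*),\qquad u_{\tau_c\gamma}=u_\gamma-\la_{c_+}.
$$

\begin{defn}
The space $E_X\subset\widetilde E_X$ is spanned by $E_X^\circ$ and the \emph{twist vectors}
$$
\theta_\gamma(\xi)=u_\gamma(\xi)+y_s(\xi)+y_{s'}(\xi^*).
$$
\end{defn}

Choose one crossing $\gamma_c=(s_c,s_c')$ of each curve. Every $v\in\widetilde E_X$ can be written as $w+\sum_cu_{\gamma_c}(\xi_c)$, where $w\in\widehat E_X$ is unique modulo the vectors $\la_{c_+}(\xi)-\la_{c_-}(\xi^*)$. Put $\xi_{s_c}=\xi_c$, $\xi_{s'_c}=\xi_c^*$, and $\xi_s=0$ for all other sides. Then $E_X$ is given by the equations
\begin{equation}
\label{defect}
w_s-w_{\bar s}^*=\xi_s-\xi_{\bar s}^*,
\end{equation}
and we define on it the skew form
\begin{equation}
\label{form}
\{v,v'\}=\{w,w'\}+\sum_s\big((\xi_s',w_s)-(\xi_s,w_s')\big).
\end{equation}

\begin{lemma}
\label{form-lemma}
The form \eqref{form} is well defined on $E_X$, independent of the chosen crossings, and non-degenerate. We have $\dim E_X=(2g-2)\dim G$ and
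\begin{equation}
\label{conj}
\{v,\la_{c_+}(\eta)\}=2(\xi_c,\eta).
\end{equation}
\end{lemma}

\begin{proof}
Take $v'=\la_p(\eta)$. By \eqref{corner} and \eqref{defect}, the first term of \eqref{form} equals $\sum(\eta,\xi_s-\xi_{\bar s}^*)$, summed over the sides issuing from $p$. The second term equals $\sum(\eta,\xi_s+\xi_{\bar s}^*)$. This proves \eqref{conj} and its analog for $c_-$, so the form is well defined.

Now move one chosen side $s$ to $\rho s$, and write $\xi=\xi_s$. Then $w$ is replaced by $w-k_s(\xi)$, and \eqref{defect} keeps its shape. By \eqref{corner}, the form changes by $B(v,v')-B(v',v)$, where
$$
B(v,v')=(\xi',\,w_{\rho s}-w_{s^-}^*-\xi_{\rho s})-(\xi'_{s^-},\xi^*).
$$
By \eqref{defect} this is $-(\xi',\xi_{s^-}^*)-(\xi'_{s^-},\xi^*)$, which is symmetric in $v,v'$. So the form does not change.

A vector of the radical has $\xi_c=0$ for all $c$ by \eqref{conj}. It therefore lies in the span of the $\la_p$, and it vanishes by \eqref{conj} again. Finally, each curve contributes $r$ generators and $r$ relations, so $\dim E_X=\dim E_X^\circ=(2g-2)\dim G$.
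\end{proof}

\subsection{Independence of the chart}
Charts can be changed in two ways. One can mutate the seed of a polygon. By (Q3), the linear part extends to an isometry of the spaces $E_X$ which fixes the other polygons and all $u_\gamma$, so \eqref{transf} applies to Weyl systems of $E_X$. One can also erase an arc between two different polygons and glue their seeds by (Q2). This does not change $E_X$, as one sees by choosing crossings which avoid the erased arc.

\begin{prop}
\label{coherence}
For each multicurve $\sigma$ there is a Hilbert space $\Hc_\sigma$ with irreducible Weyl systems $\xs_X$ of $E_X$, one for each chart, which are related by the above transformations. It is unique up to a unitary equivalence, and the latter is unique up to a phase.
\end{prop}

\begin{proof}
We have to show that a closed sequence of transformations acts trivially. First consider mutations in one polygon $Q$, with product $U$ and linear part $L$. Let $F\subset E_Q$ be the span of the unfrozen vectors. It contains the arguments of $U$ and all vectors $Lv-v$. Move $\es(v)$ to the right in the identity
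$$
U\es(Lv)U^{-1}\es(v)^{-1}=1.
$$
We obtain an identity in the Weyl system of $F$, which depends only on $Lv-v$ and on the functional $\{v,\cdot\}|_F$. Neither of these changes if $v=w+\sum u_{\gamma_c}(\xi_c)$ is replaced by the component of $w$ in $E_Q$. So the identity follows from (Q1) and Remark~\ref{faithful}.

Mutations in different polygons commute. Hence each polygon decomposition carries a well-defined family of Weyl systems, and each flip gives a well-defined transformation. The complex whose vertices are ideal triangulations and whose edges are flips becomes simply connected after squares and pentagons are attached \cite{Har86,Hat91}. These cells are the decompositions with two quadrilaterals or with one pentagon. The corresponding relations hold by the first part of the proof.
\end{proof}

The $\ag$-valued operator $\la_c$ defined by $(\la_c,\xi)=\xs_X(\la_{c_+}(\xi))$ does not depend on $X$. By \eqref{conj} and the description of the radical of $E_X^\circ$, diagonalizing these operators gives
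\begin{equation}
\label{fibers}
\Hc_\sigma=\int^\oplus_{\ag^\sigma}\Hc_{G,S_\sigma}(\mu,\mu^*)\,d\mu.
\end{equation}
We write $\Kc_\sigma$ for the part of this integral over $C^\sigma$.

A mapping class $\phi$ sends charts and crossings of $\sigma$ to those of $\phi(\sigma)$. So it defines a unitary $\phi_\sigma\colon\Hc_\sigma\to\Hc_{\phi(\sigma)}$, unique up to a phase, with
$$
\phi_\sigma\xs_X(v)\phi_\sigma^{-1}=\xs_{\phi(X)}(\phi(v))
$$
for all $X$ and $v$. If $\phi$ preserves each oriented curve of $\sigma$, then $\phi_\sigma$ acts on the fibers of \eqref{fibers} by the cluster intertwiners, because these are characterized by the same formula for $v\in E_X^\circ$. The twist $\tau_c$ with $c\in\sigma$ fixes all charts and sends $\theta_\gamma$ to $\theta_\gamma-\la_{c_+}$. By \eqref{conj}, it acts by
\begin{equation}
\label{twist}
T_c=e^{\pi i|\la_c|^2/2}.
\end{equation}

\section{Gluing operators and their cluster realization}
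\label{sec-glue}

In this section $\sigma\subset\sigma\cup c$ are multicurves, with $c\notin\sigma$. The punctures coming from $\sigma$ are called \emph{old}. An \emph{arm} of $c$ is an arc in $S_{\sigma\cup c}$ joining $c_+$ or $c_-$ to an old puncture. Since $\sigma$ is non-empty, at least one of $c_\pm$ has an arm. We call $c$ \emph{two-sided} relative to $\sigma$ if both do, and \emph{one-sided} otherwise.

\subsection{Regluing a chart}
Let $e$ be an arm from $c_+$ to an old puncture $p$. A chart $X$ of $\sigma\cup c$ is \emph{adapted} to $e$ if $e$ is the inner arc of a self-folded triangle $t$ surrounding $c_+$. A crossing $\gamma=(s,s')$ of $c$ then has $s$ running along $e$, and $\bar s=s^-$.

We define a chart $X^\gamma$ of $\sigma$ with the same polygons and seeds, by gluing $s$ to $s'$ and $\bar s$ to $\overline{s'}$. Thus $t$ is unfolded and inserted into the arc of $s'$. On the surface, each arc end at $c_-$ is prolonged clockwise along $c$ up to the crossing, and then along $e$ to $p$. The ends produced by $s$ and $s'$ are joined through $\gamma$.

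Call a crossing in $X$ of a curve of $\sigma$ \emph{good} if it does not use the side $\bar s$. Good crossings exist because the base of $t$ ends at $p$, and they are also crossings in $X^\gamma$. For $w\in\widehat E_X=\widehat E_{X^\gamma}$ and for good $\delta$, set
\begin{equation}
\label{J}
J_\gamma(w)=w+u_\gamma(w_s-w_{\bar s}^*)-k_s(w_{\bar s}^*),\qquad J_\gamma(u_\delta)=u_\delta.
\end{equation}

\begin{lemma}
\label{J-lemma}
Formula \eqref{J} defines a linear map $\widetilde E_{X^\gamma}\to\widetilde E_X$. It kills $k_s$, preserves the vectors $\la$ of the old punctures, and restricts to an isometry of $E_{X^\gamma}$ onto $E_X$.
\end{lemma}

\begin{proof}
Clearly $J_\gamma$ kills $k_s$ and fixes the corner vectors of all polygons other than $t$. Let $k',k''$ be the two remaining corner vectors of $t$. Going around the old punctures in $X^\gamma$, we meet the same corners as in $X$, with two additions. One is the corner $k_s$. The other consists of all the corners at $c_-$, which are inserted between $k'$ and $k''$. Their sum is $-\la_{c_-}(\xi)=k_s(\xi^*)$, whereas
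$$
J_\gamma(k'(\xi)+k''(\xi))=k'(\xi)+k''(\xi)-k_s(\xi^*).
$$
So the sum of the corners between two good sides in $X^\gamma$ is mapped to the corresponding sum in $X$. This proves that $J_\gamma$ respects \eqref{u-rel} and preserves the old vectors $\la$.

Let $v\in E_{X^\gamma}$ be written using good crossings. Put $\eta=w_{\bar s}^*$ and $\zeta=w_s-\eta$. In $J_\gamma v$, the vector $w$ is replaced by $w-k_s(\eta)$ and the term $u_\gamma(\zeta)$ is added. The new coefficients on $s$ and $\bar s$ are $\zeta$ and $0$. Using $w_{s'}=w_s^*$, one checks that the equations \eqref{defect} for $X^\gamma$ become those for $X$. By \eqref{corner}, the first term of \eqref{form} changes by $(\eta',\zeta)-(\eta,\zeta')$. The sides $s$ and $s'$ contribute
$$
(\zeta',\zeta+w_s)-(\zeta,\zeta'+w_s')=(\zeta',\eta)-(\zeta,\eta').
$$
These cancel, so $J_\gamma$ is isometric. It is bijective by Lemma~\ref{form-lemma}.
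\end{proof}

There is therefore a unitary $I_\gamma\colon\Hc_{\sigma\cup c}\to\Hc_\sigma$, unique up to a phase, such that
$$
I_\gamma\,\xs_X(J_\gamma v)\,I_\gamma^{-1}=\xs_{X^\gamma}(v).
$$
It intertwines the operators $\la$ of the curves of $\sigma$.

\begin{lemma}
\label{I-lemma}
The operator $I_\gamma$ depends only on the crossing $\gamma$ and its two arcs, and not on the rest of $X$. If $X$ is adapted to arms at both $c_+$ and $c_-$, then $I_\gamma$ does not change when the names $c_\pm$ are exchanged.
\end{lemma}

\begin{proof}
The linear part of a mutation preserves $w_s$, $w_{\bar s}$, $k_s$ and $u_\gamma$, so it commutes with $J_\gamma$. Moreover $J_\gamma$ fixes the unfrozen vectors of every polygon. Hence $I_\gamma$ is unchanged by mutations, and by flips of arcs other than the sides of $t$ and the arc of $s'$. Such flips connect all triangulations containing these arcs \cite{Hat91}.

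For the second claim, choose old crossings which avoid both $\bar s$ and $\overline{s'}$. Then $J_\gamma$ adds to $v$ the vector $u_\gamma(\zeta)+\la_{c_+}(\eta)$. Exchanging the names replaces $\zeta,\eta$ by $\zeta^*,\eta^*$, and leaves this vector the same.
\end{proof}

\subsection{Spinning around a curve}
\begin{lemma}
\label{step}
Let $X$ be a triangulation adapted to $e$. Choose the seeds of $t$ and of the triangle $t'$ containing $s'$ so that $s$ and $s'$ issue from their apexes. Then
$$
I_{\rho_-\gamma}\doteq I_\gamma V_\gamma,\qquad V_\gamma=\prod_m\Phi_{j_m}\big(\xs_X(\theta_\gamma(\alpha_{j_m})+n_m)\big),
$$
where the $n_m$ are combinations of unfrozen vectors of $t$ and $t'$, and every $j$ occurs among the $j_m$.
\end{lemma}

\begin{proof}
The chart $X^{\rho_-\gamma}$ is obtained from $X^\gamma$ by the flip of Lemma~\ref{flip}, and $J_\gamma$ sends the arguments of this flip to the vectors in the statement. It remains to check that $J_\gamma L=J_{\rho_-\gamma}$, where $L$ is the linear part of the flip. On $\widehat E_X$ this follows from \eqref{flip-linear} and \eqref{u-rel}, since $J_\gamma$ kills $k_s$ and fixes $k_{s'}$. For a good crossing $\delta$, the map $L$ fixes $u_\delta$ unless $\delta$ uses $s'^-$. In that case $s'^-=\rho s$ in the new chart, where $s$ occupies the former place of $s'^-$. So $L$ changes $u_\delta$ by a vector $k_s(\xi)$, which $J_\gamma$ kills.
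\end{proof}

Write $\Hc^+_{\sigma\cup c}$ for the subspace of $\Hc_{\sigma\cup c}$ on which $\la_c\in C$. Since $C^*=C$, it does not depend on the orientation of $c$.

\begin{prop}
\label{limit}
The infinite product
$$
\Gs_e=I_\gamma\,V_\gamma\,V_{\rho_-\gamma}\,V_{\rho_-^2\gamma}\cdots
$$
converges strongly on $\Hc^+_{\sigma\cup c}$. It defines an isometry into $\Hc_\sigma$ which intertwines the operators $\la$ of the curves of $\sigma$. Up to a phase, it depends only on the arm $e$.
\end{prop}

\begin{proof}
After $n$ full turns, a factor $\Phi_j(x)$ of the product reappears as $\Phi_j(x_n)$, where
$$
x_n=T_c^nxT_c^{-n}=x-n(\la_c,\alpha_j).
$$
This is the position operator of a free particle. Let $\psi$ be a smooth vector whose $\la_c$-support is a compact subset of $C$. By the non-stationary phase estimate \cite[Theorem XI.14]{RS79}, for some $\delta>0$ the part of $\psi$ with $x_n>-\delta n$ has norm $O(n^{-2})$. By Lemma~\ref{dilog}, the norms $\|(\Phi_j(x_n)-1)\psi\|$ are summable. Such vectors $\psi$ are dense, so the product converges.

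Up to phases, $\Gs_e$ is the limit of $I_{\rho_-^n\gamma}$. For a fixed adapted triangulation, every crossing of $c$ has the form $\rho_-^n\gamma$, so the limit does not depend on $\gamma$. Two adapted triangulations related by a flip share an arc at $c_-$. Take $\gamma$ on this arc. By Lemma~\ref{I-lemma}, both give the same operators $I_{\tau_c^n\gamma}$, and hence the same limit.
\end{proof}

\begin{prop}
\label{two-sided}
If $c$ is two-sided, then up to a phase $\Gs_e$ does not depend on $e$.
\end{prop}

\begin{proof}
If $e$ and $e'$ are disjoint arms at $c_+$ and $c_-$, there is a triangulation adapted to both. By Lemma~\ref{I-lemma}, both $\Gs_e$ and $\Gs_{e'}$ are then limits of $I_{\tau_c^n\gamma}$. Two disjoint arms at $c_+$ are both disjoint from some arm at $c_-$, so they give the same operator.

Finally, let $e_1,e_2$ be intersecting arms at $c_+$. Follow $e_2$ from its old end to the first intersection with $e_1$, and then follow $e_1$ to $c_+$. The new arm can be made disjoint from $e_1$, and it has fewer intersections with $e_2$. We conclude by induction.
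\end{proof}

When $\Gs_e$ does not depend on $e$, we denote it by $\Gs_c$ and call it the \emph{gluing operator}. We shall see in Proposition~\ref{one-sided} that this is always the case.

\subsection{Commutativity of gluing operators}
\begin{prop}
\label{square}
Let $\sigma\cup c\cup c'$ be a multicurve, and let $e$ be an arm of $c$ relative to $\sigma$ which is disjoint from $c'$. Assume that $\Gs_{c'}$ is well defined relative to both $\sigma$ and $\sigma\cup c$. Then
$$
\Gs_e\Gs_{c'}\doteq\Gs_{c'}\Gs_e
$$
as maps to $\Hc_\sigma$ from the subspace of $\Hc_{\sigma\cup c\cup c'}$ on which $\la_c,\la_{c'}\in C$.
\end{prop}

\begin{proof}
Say $e$ issues from $c_+$. We choose three further arcs in $S_{\sigma\cup c\cup c'}$, each disjoint from $e$ and from the previous ones. The arc $e'$ joins $c_-$ to a puncture of $\sigma$ if its component has one, and is a loop at $c_-$ otherwise. The arc $d$ joins one of $c'_\pm$, say $c'_+$, to $c_-$ or to a puncture of $\sigma$. The arc $d'$ joins $c'_-$ to such a puncture if its component has one, and is a loop at $c'_-$ otherwise. These choices are possible because every complementary region adjacent to an arc already chosen has $c_-$ or a puncture of $\sigma$ on its boundary.

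Take a triangulation $X$ containing the four arcs and adapted to $e$ and $d$. Let $\gamma$ be a crossing of $c$ on $e,e'$, and $\gamma'$ a crossing of $c'$ on $d,d'$. Regluing one curve leaves the chart adapted to the other, and $(X^\gamma)^{\gamma'}=(X^{\gamma'})^\gamma$. The maps $J_\gamma$ and $J_{\gamma'}$ involve different self-folded triangles, and each crossing is good for the other. By \eqref{J} the two maps commute, so
$$
I_\gamma I_{\gamma'}\doteq I_{\gamma'}I_\gamma.
$$
Replace $\gamma'$ by $\tau_{c'}^m\gamma'$. The arcs $e,e'$ do not touch $c'_\pm$, so by Lemma~\ref{I-lemma} neither operator $I_\gamma$ depends on $m$. Letting $m\to\infty$ gives $I_\gamma\Gs_{c'}\doteq\Gs_{c'}I_\gamma$. By assumption, the two operators $\Gs_{c'}$ do not depend on $\gamma$. Now replace $\gamma$ by $\tau_c^n\gamma$ and let $n\to\infty$.
\end{proof}

\section{Unitarity of the gluing operators}
\label{sec-unit}

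\begin{theorem}
\label{unitary}
For a two-sided curve $c$, the isometry $\Gs_c\colon\Hc^+_{\sigma\cup c}\to\Hc_\sigma$ is onto.
\end{theorem}

We first assume that the component of $S_\sigma$ containing $c$ is not a once-punctured torus. Then the component of $c_-$ in $S_{\sigma\cup c}$ has either two old punctures or positive genus. So there are two disjoint non-isotopic arms at $c_-$, and an arm $e$ at $c_+$ disjoint from both. Choose a triangulation $X$ adapted to $e$ in which $c_-$ has valence two. Let $t_1,t_2$ be the triangles at $c_-$, both with apex $c_-$, and let $\gamma=(s,s')$ with $s'$ in $t_1$.

Write $\la=\la_c$, $T=T_c$ and $V=V_\gamma V_{\rho_-\gamma}$. Then $\Gs_c=I_\gamma\Omega$, where
$$
\Omega=\lim_{m\to\infty}\Omega_m,\qquad\Omega_m=\Phi_{j_0}(x_0)\cdots\Phi_{j_{m-1}}(x_{m-1}),\qquad x_m=\xs_X(\beta_m).
$$
If $V$ has $l$ factors, then $j_{m+l}=j_m$ and $x_{m+l}=Tx_mT^{-1}$. We fix a smooth vector $\psi\in\Hc_{\sigma\cup c}$ and put $\psi_m=\Omega_m^{-1}\psi$.

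\subsection{A consequence of the pentagon identity}
\begin{prop}
\label{summable}
We have $\sum_m\ha{f_{j_m}(x_m)\psi_m,\psi_m}<\infty$.
\end{prop}

\begin{proof}
In $X^\gamma$ the triangles $t,t_1,t_2$ form a pentagon $Q$. Let $F\subset E_Q$ be the span of its unfrozen vectors. The product $V$ moves $t$ across $t_1$ and then across $t_2$.

Consider also the flip of the diagonal between $t_1$ and $t_2$, performed in three stages. We move the apex of $t_1$ to the far end of this diagonal, apply Lemma~\ref{flip}, and move the apex of $t_1$ back to $c_-$. Let $U$ be the resulting product of dilogarithms. Now $t_1$ is the only triangle with a corner at $c_-$. Let $V'$ be the product which moves $t$ across it. All arguments are regarded as vectors of $F$ by means of the linear parts.

Moving $t$ and then flipping leads to the same seed of $Q$ as flipping and then moving $t$. The linear parts agree as well. Indeed, in both cases the passage of $t$ is given by \eqref{flip-linear} for the corner of the quadrilateral $t_1\cup t_2$ at $c_-$, and by (Q3) this commutes with mutations inside the quadrilateral. By (Q1), the element $z=V^{-1}UV'U^{-1}$ commutes with every Weyl operator of $E_Q$.

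Let $\chi\colon F\to\R$ be the sum of the $r$ coordinates on the diagonal between $t_1$ and $t_2$. By Lemma~\ref{flip}, $\chi=1$ on the arguments of $V_{\rho_-\gamma}$ and on those of the middle stage of $U$. It vanishes on all other arguments of $V$ and $U$. It also vanishes on those of $V'$, since the middle stage fixes the base and the unfrozen vectors of $t_1$.

For real $a$, let a subscript $a$ indicate that we use the Weyl system $\xs_X\circ J_\gamma+a\chi$ of $F$. Conjugation by a Weyl operator of $E_X$ shifts the arguments by a functional $\{w,\cdot\}$ with $w\in E_Q$. By Remark~\ref{faithful} such shifts do not change $z_a$, so $z_a$ is a scalar. The operator $U_a$ commutes with $\la$. The operators $T^nV_aT^{-n}$ and $T^nV'T^{-n}$ tend to $1$ on $\Hc^+_{\sigma\cup c}$, as in Proposition~\ref{limit}. Hence $z_a=1$, that is,
$$
V_a=U_aV'U_a^{-1}.
$$
We differentiate at $a=0$ on smooth vectors. The operator $N=\frac1{2\pi i}\dot UU^{-1}$ is a finite sum of unitary conjugates of operators $f_j(\xs(\beta))$. It is therefore non-negative, and it commutes with $T$. We obtain
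$$
\sum_m\Omega_mf_{j_m}(x_m)\Omega_m^{-1}=\frac1{2\pi i}\dot VV^{-1}=N-VNV^{-1},
$$
where $m$ runs over the factors of $V_{\rho_-\gamma}$. Conjugate this by $\Omega_{nl}T^n$ and sum over $n\ge0$. The right hand side telescopes. So the terms of our series which come from crossing $t_2$ add up to at most $\ha{N\psi,\psi}$. For those coming from $t_1$, repeat the argument with $\rho_-\gamma$ and $V_\gamma^{-1}\psi$ in place of $\gamma$ and $\psi$.
\end{proof}

Let $\Lambda\subset E_X$ be the span of the vectors $\la_{c_+}(\xi)$, and $\Lambda^\perp$ its orthogonal for the skew form.

\begin{cor}
\label{tight}
We have $\sup_m\|(\es(v)-1)\psi_m\|\to0$ as $v\to0$ in $\Lambda^\perp$.
\end{cor}

\begin{proof}
For $v\in\Lambda^\perp$, the numbers $a_m=\{v,\beta_m\}$ are periodic in $m$, and hence are $O(|v|)$. Dropping the index $j_m$, we have
$$
\ha{\es(v)\psi_{m+1},\psi_{m+1}}-\ha{\es(v)\psi_m,\psi_m}=\ha{\Big(\frac{\Phi(x_m)}{\Phi(x_m+a_m)}-1\Big)\es(v)\psi_m,\psi_m}.
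$$
For $|v|\le1$, Lemma~\ref{dilog} and the Cauchy--Schwarz inequality bound this by a constant times $|v|\ha{f(x_m)\psi_m,\psi_m}$. Sum over $m$ and use Proposition~\ref{summable}.
\end{proof}

\subsection{Completeness}
Complete $\Lambda$ to a Darboux decomposition of $E_X$. This gives
$$
\Hc_{\sigma\cup c}=L^2(\ag,dq)\otimes\Hc_1,\qquad\la=\frac1{\pi i}\nabla_q,\qquad TqT^{-1}=q+\la.
$$
With $q_j=(q,\alpha_j)$, we have $x_m=-q_{j_m}+\xs_X(\eta_m)$ for some $\eta_m\in\Lambda^\perp$. Put
$$
\Psi_n=T^{-n}\psi_{nl},\qquad\text{so that}\qquad\Psi_{n+1}=T^{-1}V^{-1}\Psi_n,
$$
and abbreviate $H_m=h_{j_m}(x_m)^{1/2}$ for $0\le m<l$. By Proposition~\ref{summable}, the sequences $\|H_m\Omega_m^{-1}\Psi_n\|$ are square-summable in $n$. By Lemma~\ref{dilog}, so are the sequences $\|\Omega_m^{-1}\Psi_n-\Psi_n\|$. Therefore
$$
\epsilon_n=\sum_{m<l}\big(\|H_m\Omega_m^{-1}\Psi_n\|+\|H_m\Psi_n\|\big)\qquad\text{satisfies}\qquad\sum_n\epsilon_n^2<\infty.
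$$

Fix $\delta>0$. Let $\Mc$ be the average of $\es(v)$ over a centered Gaussian measure on $\Lambda^\perp$, chosen so that $\Mc=e^{-\varepsilon|\la|^2}\otimes\Mc_1$. This is a self-adjoint contraction which commutes with $T$. By Corollary~\ref{tight}, we may choose the variance so small that
\begin{equation}
\label{smoothing}
\|\Mc\Psi_n-\Psi_n\|\le\delta\qquad\text{for all }n.
\end{equation}
Below, the sign $\lesssim$ hides constants which may depend on $\Mc$. With $A,\kappa$ as in Lemma~\ref{dilog}, set
$$
w_j=\min(1,e^{-Aq_j}),\qquad\widetilde w_j=\min(1,e^{-\kappa q_j/2}),\qquad\omega_j=e^{-\kappa|q_j|/2}.
$$

\begin{lemma}
\label{weights}
For $j=j_m$ and all vectors $\chi$, we have $\|w_j\Mc\chi\|\lesssim\|H_m\chi\|$ and $\|H_m\Mc\chi\|\lesssim\|\widetilde w_j\chi\|$.
\end{lemma}

\begin{proof}
Let $x=x_m$ and $y=-q_j$. Since $x-y$ comes from $\Lambda^\perp$, the operator $e^{iax}\Mc e^{-iay}$ is again an integral of $\es(v)$ over $\Lambda^\perp$. Its density is a Gaussian, and is an entire $L^1$-valued function of $a$. Evaluating at imaginary $a$ shows that
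$$
\big\|\mathbf 1_{[k,k+1]}(x)\,\Mc\,\mathbf 1_{[k',k'+1]}(y)\big\|=O\big(e^{-B|k-k'|}\big)
$$
for every $B$. By the Schur test, $F_1(x)\Mc F_2(y)$ is bounded whenever $F_1(a)F_2(a')$ grows at most exponentially in $|a-a'|$. Both inequalities now follow from the bounds on $h_j$ in Lemma~\ref{dilog}.
\end{proof}

The free evolution lingers near the walls of $C$ when the momentum is small. This does not happen for functions which are antisymmetric under $W$.

\begin{lemma}
\label{free}
If $\phi$ is antisymmetric in $q$ under $W$, then $\sum_{n\ge0}\|\omega_j\Mc T^{-n}\phi\|^2\lesssim\|\phi\|^2$.
\end{lemma}

\begin{proof}
The factors of $\Mc T^{-n}$ acting in the directions orthogonal to $\alpha_j$ and in $\Hc_1$ are contractions commuting with $\omega_j$. So it suffices to treat odd functions of one variable $q$. On these, $\omega_j\Mc^2T^n\omega_j$ has the kernel
$$
c_n\,\omega_j(q)\,\omega_j(q')\big(e^{-a_n(q-q')^2}-e^{-a_n(q+q')^2}\big),
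$$
with $c_n=O(|n|^{-1/2})$, $a_n=O(|n|^{-1})$ and $\operatorname{Re}a_n>0$. Its norm is $O(|n|^{-3/2})$, which is summable. Hence the map $\phi\mapsto(\omega_j\Mc T^{-n}\phi)_n$ composed with its adjoint is bounded on $\ell^2$.
\end{proof}

\begin{prop}
\label{complete}
We have $\|\psi\|\le|W|^{1/2}\|\Omega^*\psi\|$.
\end{prop}

\begin{proof}
Let $\mathbf 1_C$ be the indicator function of $\{q\in C\}$, and put
$$
K=\Mc\mathbf 1_C\Mc,\qquad K'=TKT^{-1}.
$$
Fix $n_0$, and let $\phi$ be the antisymmetric extension of $\mathbf 1_C\Mc\Psi_{n_0}$. Then $\|\phi\|\le|W|^{1/2}\|\psi\|$. For $n\ge n_0$ consider
$$
\chi_n=\Mc T^{n_0-n}\phi,\qquad b_n=\ha{\Mc K\chi_n,\Psi_n}.
$$
The recursion for $\Psi_n$ gives
\begin{equation}
\label{increment}
b_{n+1}-b_n=\ha{(V-1)\Mc K'\chi_n,\Psi_n}+\ha{(K'-K)\chi_n,\Mc\Psi_n}.
\end{equation}
In the variable $q$, the operators $\Mc$ and $\Mc T^{\pm1}$ are convolutions with decaying Gaussians. So they are bounded on $L^2$ spaces with exponential weights.

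In the first term of \eqref{increment}, write $V-1=\sum_{m<l}\Omega_m(\Phi_{j_m}(x_m)-1)$. By Lemma~\ref{dilog} the term is $\lesssim\epsilon_n\sum_m\|H_m\Mc K'\chi_n\|$. By Lemma~\ref{weights} and the inequality $\widetilde w_j\mathbf 1_C\le\omega_j$,
$$
\|H_m\Mc K'\chi_n\|\lesssim\|\widetilde w_jK'\chi_n\|\lesssim\|\omega_j\chi_n\|,\qquad j=j_m.
$$
In the second term, write
$$
K'-K=[\Mc T,\mathbf 1_C]\,\Mc T^{-1}-[\Mc,\mathbf 1_C]\,\Mc.
$$
The kernel of either commutator vanishes at $(q,q')$ unless $q_j$ and $q_j'$ have opposite signs for some $j$. In that case $|q_j|+|q_j'|\le|\alpha_j||q-q'|$. So the term is $\lesssim\sum_j\|\omega_j\chi_n\|\,\|w_j\Mc\Psi_n\|$, and $\|w_j\Mc\Psi_n\|\lesssim\epsilon_n$ by Lemma~\ref{weights}. Summing \eqref{increment} with the help of Lemma~\ref{free}, we get
\begin{equation}
\label{drift}
|b_\infty-b_{n_0}|\lesssim\|\psi\|\Big(\sum_{n\ge n_0}\epsilon_n^2\Big)^{1/2}.
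\end{equation}

We now estimate the two ends. As $n\to\infty$, the operator $T^n\mathbf 1_CT^{-n}=\mathbf 1_C(\la+q/n)$ converges strongly to $\mathbf 1_C(\la)$. Therefore
$$
b_\infty=\ha{\Omega\,\mathbf 1_C(\la)\Mc^4T^{n_0}\phi,\psi},\qquad|b_\infty|\le|W|^{1/2}\|\psi\|\,\|\Omega^*\psi\|.
$$
On the other hand, $\|w_j\Mc\Psi_{n_0}\|\to0$ for all $j$ as $n_0\to\infty$. This means that $\Mc\Psi_{n_0}$ concentrates inside $C$, at a distance from the walls which tends to infinity. Hence $\mathbf 1_C\Mc^2\phi-\Mc^3\Psi_{n_0}\to0$, and
$$
b_{n_0}-\ha{\Mc^5\Psi_{n_0},\Psi_{n_0}}\to0.
$$
By \eqref{smoothing}, the last scalar product differs from $\|\psi\|^2$ by at most $5\delta\|\psi\|$. Let $n_0\to\infty$ in \eqref{drift}, and then let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unitary}]
Smooth vectors are dense, so Proposition~\ref{complete} shows that $\Omega^*$ is injective. Hence $\Gs_c$ is onto, unless $c$ lies in a once-punctured torus.

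To treat this case, compute $\Gs_c$ for any two-sided curve in a chart $X$ adapted to arms at both $c_\pm$. In $X^\gamma$ the two self-folded triangles form an annulus. Let $F$ be the span in $\widehat E_X$ of their unfrozen vectors and of the vectors of the two arcs crossing $c$. Then $F$ contains the arguments of $V_\gamma$, as well as the vectors $-k_s(\xi)-k_{s'}(\xi^*)$ which $J_\gamma$ sends to $\la_{c_+}(\xi)$. So $\Gs_cI_\gamma^{-1}$ is given by a formula in the Weyl system of $F$, and neither $F$ nor this formula depends on $S$, $\sigma$ or $c$.

Suppose that no curve of $\sigma$ has both of its punctures in the component containing $c$. Then $F$ embeds into $E_{X^\gamma}$, so its Weyl system is quasi-equivalent to the regular one. The range projection of $\Gs_c$ is thus the same element of the regular von Neumann algebra of $F$ in all such situations. One of them is a curve in a once-punctured torus. Another is a non-separating curve in a once-punctured component of genus two, and there we know that the projection equals $1$.
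\end{proof}

\subsection{One-sided curves}
\begin{prop}
\label{one-sided}
For a one-sided curve $c$, the operator $\Gs_e$ is onto, and up to a phase it does not depend on $e$.
\end{prop}

\begin{proof}
One component of $S_{\sigma\cup c}$ has $c_-$ as its only puncture, and so it has positive genus. Choose a non-separating curve $c'$ in this component. It is disjoint from every arm of $c$, and it is two-sided relative to both $\sigma$ and $\sigma\cup c$. Moreover $c$ is two-sided relative to $\sigma\cup c'$. Proposition~\ref{square} gives $\Gs_e\Gs_{c'}\doteq\Gs_{c'}\Gs_e$. Three of the four operators here belong to two-sided curves. By Proposition~\ref{two-sided} and Theorem~\ref{unitary}, they are unitary and independent of $e$. The same then holds for the fourth.
\end{proof}

\section{Mapping class groups of closed surfaces}
\label{sec-closed}

\begin{proof}[Proof of Theorem~\ref{main}]
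We have constructed a unitary $\Gs_c\colon\Kc_{\sigma\cup c}\to\Kc_\sigma$, well defined up to a phase, for every pair of multicurves $\sigma\subset\sigma\cup c$. Given $\sigma\cup c\cup c'$, at least one of $c,c'$ has an arm relative to $\sigma$ which is disjoint from the other. So Proposition~\ref{square} shows that any two gluing operators commute up to a phase.

It follows that $\sigma\mapsto\Kc_\sigma$ is a functor from the poset of multicurves, ordered by reverse inclusion, to the groupoid of Hilbert spaces and unitaries modulo phases. The geometric realization of this poset is the barycentric subdivision of the complex of curves of $S$. By Harer's theorem \cite[Theorem 3.5]{Har86}, that complex is homotopy equivalent to a wedge of spheres of dimension $2g-2$. Since $g\ge2$, it is connected and simply connected. So the functor is isomorphic to a constant one. In other words, there are a Hilbert space $\Hc_{G,S}$ and unitaries $\iota_\sigma\colon\Kc_\sigma\to\Hc_{G,S}$ with $\iota_{\sigma\cup c}\doteq\iota_\sigma\Gs_c$. By connectedness, they are unique up to phases and a common unitary.

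The gluing operators depend on no choices, so they commute with the maps $\phi_\sigma$ up to phases. Therefore
$$
\varrho(\phi)=\iota_{\phi(\sigma)}\,\phi_\sigma\,\iota_\sigma^{-1}
$$
does not depend on $\sigma$, up to a phase, and it defines a projective representation of $\Gamma_S$. This proves part (3).

For an oriented curve $c$, let $c_+$ be its left side, and transport the operator $\la_c$ to $\Hc_{G,S}$ by $\iota_\sigma$ for any $\sigma\ni c$. The result does not depend on $\sigma$, by Proposition~\ref{limit}. Part (2) now follows from \eqref{fibers} and the description of $\phi_\sigma$ after it. For part (1), take $\sigma$ containing the curves in question, and use \eqref{twist} and the relation $\la_{c_+}(\xi)=\la_{c_-}(\xi^*)$.
\end{proof}

We conclude by spelling out the theorem for pants decompositions. Let $\Hc(\mu_1,\mu_2,\mu_3)$ be the cluster Hilbert space of the thrice-punctured sphere. It is a space of functions in $\frac12(\dim G-3r)$ variables.

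\begin{cor}
Every pants decomposition $\sigma$ of $S$ gives an equivalence
$$
\Hc_{G,S}\simeq\int^\oplus_{C^{3g-3}}\bigotimes_P\Hc(\mu_{\partial P})\,d\mu,
$$
where $P$ runs over the pairs of pants, and the two sides of each curve $c$ carry the labels $\mu_c$ and $\mu_c^*$. If $\sigma'$ is obtained from $\sigma$ by replacing $c$ with $c'$, the two equivalences are related by the unitary $\Gs_{c'}^{-1}\Gs_c$, which preserves the labels of all other curves. The product of these fusion and modular operators along any closed sequence of moves is a constant phase.
\end{cor}

\begin{proof}
This is Theorem~\ref{main}, together with the equality $\iota_{\sigma'}^{-1}\iota_\sigma\doteq\Gs_{c'}^{-1}\Gs_c$.
\end{proof}

The vectors of $\Hc_{G,S}$ are thus functions of $(g-1)\dim G$ variables, which is half the dimension of the Hitchin component.

\end{document}
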